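\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title{Escape and Recurrence in a Mixing Random Force Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a particle with fixed initial velocity $v_0$ in a stationary,
strongly mixing force field on $\R^d$, without assuming isotropy, symmetry or
Poisson structure. For $d\ge4$, outside an event of probability
$O(|v_0|^{3-d+\eps})$, the speed tends to infinity and the rescaled velocity
converges to a self-similar diffusion. For almost every $v_0$ the exceptional
event is exactly the event that the velocity is recurrent. For $d=2,3$ and
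almost every $v_0$ the velocity is recurrent with probability one.
\end{abstract}

\section{Introduction}

A particle in a stationary random force field $F$ on $\R^d$ obeys the equation
\begin{equation}\label{newton}
\ddot X(t)=F(X(t)),\qquad X(0)=0,\quad \dot X(0)=v_0 .
\end{equation}
We write $V=\dot X$, keep the non-random vector $v_0$ fixed, and let
$t\to\infty$.

At speed $\rho$ the particle crosses about $\rho t$ correlation lengths in time
$t$, and each of them changes its velocity by about $1/\rho$. If these changes
are nearly independent, their sum becomes comparable to $\rho$ when
$t\sim\rho^3$. One therefore expects $V(c^3t)/c$ to approach a diffusion as
$c\to\infty$. Gradient fields must be left out, because they conserve energy.
An exceptional event must also be allowed, because the field may trap the
particle.

The diffusion approximation on the time scale $|v_0|^3$, with
$|v_0|\to\infty$, is due to Kesten and Papanicolaou \cite{KP} for $d\ge3$.
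For gradient fields it was extended to the plane by D\"urr, Goldstein and
Lebowitz \cite{DGL} and by Komorowski and Ryzhik \cite{KR2}, and to polynomially
longer times in \cite{KR}.

The work closest to this one is that of Dolgopyat and Koralov \cite{DK}, who
treated fixed $v_0$ and infinite time. Their field is a Poisson superposition of
compactly supported forces whose law is isotropic and invariant under
$f\mapsto-f$. For $d\ge4$ they proved convergence of $V(c^3t)/c$ on an event
whose probability tends to one as $|v_0|\to\infty$. They used rotation
invariance to rule out self-intersections, and left general mixing fields as an
open question. For $d=2,3$ they predicted that $|V(t)|\to\infty$ has probability
zero, and that the limit theorem nevertheless holds. Later, Aguer,
De Bi\`evre, Lafitte and Parris \cite{ADLP} derived the growth exponents for
general fields from a random walk approximation. Soret and De Bi\`evre \cite{SD}
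adapted the method of \cite{DK} to a Markov chain model of a time-dependent
potential in which recollisions are ignored.

Here we answer the question about mixing fields for every $v_0$, with a
polynomial bound on the exceptional probability. For almost every $v_0$ we
identify the exceptional event, and we prove the first prediction for $d=2,3$.
The second prediction, the limit theorem for $d=2,3$, is not proved here.

Several ideas are taken from earlier work. Expanding the force along the
tangent line and stopping before a self-intersection goes back to \cite{KP}.
From \cite{DK} we take the use of an auxiliary process that agrees with the
particle until such a time, and the plan of starting the diffusion approximation
when the speed reaches $\eps c$. Rotation invariance is replaced by homogeneous
eigenfunctions of the limiting generator and by a local estimate for the
position (Lemma~\ref{local}). The recurrence statements come from a volume
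argument: all escaping orbits have to pass through a set that is too small to
hold them. Arguments of this type are familiar in models of Fermi acceleration
\cite{D,DS}.

\section{The Force Field}

Let $d\ge2$, and let $F$ be a stationary random element of $C^2(\R^d,\R^d)$.
Let $B_\ell$ be the open ball of radius $\ell$ about the origin, and put
\[
\alpha(\ell)=\sup\big\{|\PP(S\cap S')-\PP(S)\PP(S')|:\
S\in\sigma(F|_{B_\ell}),\ S'\in\sigma(F|_{\R^d\setminus B_{2\ell}})\big\}.
\]
Throughout the paper we assume the following.
\begin{itemize}
\item[(F1)] $\EE F(0)=0$, and $\|F\|_{C^2(B_1)}$ has moments of all orders.
\item[(F2)] $\alpha(\ell)=O(\ell^{-N})$ for every $N$.
\end{itemize}
By (F1) the field grows sublinearly, so (\ref{newton}) has a global solution.
We use (F2) through the inequality
\begin{equation}\label{cov}
|\mathrm{Cov}(\eta,\eta')|\le8\,\alpha(\ell)^{1/2}\|\eta\|_4\|\eta'\|_4 ,
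\end{equation}
valid when $\eta$ is determined by the field in a ball of radius $\ell$ and
$\eta'$ by the field outside the concentric ball of radius $2\ell$
\cite[Appendix III]{HH}. In particular $R_{ij}(x)=\EE F_i(0)F_j(x)$ is of class
$C^4$, and it decays with its derivatives faster than any power. For $v\ne0$ let
\[
A(v)=\int_0^\infty R(tv)\,dt,\qquad a=A+A^T,\qquad b_j=\sum_i\partial_iA_{ij},
\]
\[
L=\sum_{i,j}\partial_iA_{ij}\partial_j
=\frac12\sum_{i,j}a_{ij}\partial_i\partial_j+\sum_jb_j\partial_j .
\]
The matrices $A$ and $a$ are homogeneous of degree $-1$, the vector $b$ is
homogeneous of degree $-2$, and $a\ge0$. For $d\ge3$ we also assume
\begin{itemize}
\item[(F3)] $a(v)$ is positive definite for all $v\neq0$.
\end{itemize}

Every field with a finite range of dependence satisfies (F2). The fields of
\cite{DK} satisfy all our assumptions. To check (F3), note that in the isotropic
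case $\widehat R(k)$ has an eigenvalue $f_1(|k|)\ge0$ along $k$ and an eigenvalue
$f_2(|k|)\ge0$ on $k^\perp$. For a unit vector $e$, the matrix $a(e)$ is a
constant multiple of $\int_{e^\perp}\widehat R$. Its eigenvalues $\sigma^2$
along $e$ and $\lambda^2$ on $e^\perp$ therefore satisfy
\[
\sigma^2=C\int_{e^\perp}f_2,\qquad
(d-1)\lambda^2=C\int_{e^\perp}\big(f_1+(d-2)f_2\big).
\]
So for $d\ge3$ the hypothesis $\sigma^2>0$ of \cite{DK} implies (F3). In this
case $A=a/2$, and $L$ is the generator used there.

\section{Formulation of the Main Results}

For $d\ge4$ the diffusion with generator $L$ has a limit in law as its starting
point tends to the origin (Lemma~\ref{entrance}). We denote this limit by
$\overline V$.

Write $X[0,s]$ for the trajectory up to time $s$, and put
$t^-=t-|V(t)|^{5/2}$. Let $\Omega_{v_0}$ be the event that, as $t\to\infty$,
\begin{equation}\label{A1}
\frac{\ln|V(t)|}{\ln t}\to\frac13,
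\end{equation}
\begin{equation}\label{A2}
\sup_{t^-\le s\le t}\frac{|V(s)-V(t)|}{|V(t)|}\to0,\qquad
\liminf\frac{\dist(X(t),X[0,t^-])}{|V(t)|^3}>3 .
\end{equation}
On this event both $X(t)$ and $V(t)$ tend to infinity. Conditions (\ref{A1})
and (\ref{A2}) do not depend on the choice of the time origin. We call the
velocity \emph{recurrent} if $\liminf_{t\to\infty}|V(t)-v_0|=0$.

\begin{theorem}\label{t1}
Let $d\ge4$ and assume {\rm(F1)--(F3)}.

(a) For each $\eps\in(0,1)$ there is $C$ such that
$\PP(\Omega_{v_0})\ge1-C|v_0|^{3-d+\eps}$ for all $v_0\neq0$.

(b) Let $v_0$ be arbitrary, and let $\Omega'\subseteq\Omega_{v_0}$ be any event
of positive probability. Conditioned on $\Omega'$,
\[
\Big(\frac{V(c^3t)}{c},\ \frac{X(c^3t)}{c^4}\Big)\ \Longrightarrow\
\Big(\overline V(t),\ \int_0^t\overline V(s)\,ds\Big)\qquad\text{as }c\to\infty,
\]
in the topology of locally uniform convergence.

(c) For Lebesgue almost every $v_0$, the velocity is almost surely recurrent on
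the complement of $\Omega_{v_0}$. In particular $\Omega_{v_0}$ coincides with
$\{|V(t)|\to\infty\}$ up to a null set.
\end{theorem}

\begin{theorem}\label{t2}
Let $d=2$ and assume {\rm(F1), (F2)}, or let $d=3$ and assume {\rm(F1)--(F3)}.
Then for Lebesgue almost every $v_0$ the velocity is almost surely recurrent.
In particular $\PP(|V(t)|\to\infty)=0$.
\end{theorem}

Parts (a) and (b) of Theorem~\ref{t1} contain the main theorem of \cite{DK}. By
part (c), for almost every $v_0$ the event $\Omega_{v_0}$ cannot be enlarged
without including trajectories whose speed does not tend to infinity. By
Theorem~\ref{t2}, escape to infinity requires $d\ge4$.

\medskip\noindent{\bf Remark.}
We do not claim that the exponent in (a) is optimal, and we have not removed
the words ``almost every'' from the recurrence statements. Theorem~\ref{t2}
also shows what a limit theorem for $d=2,3$ must deal with. The particle slows
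down again and again, and it may then leave along the path by which it arrived.
(It does so exactly if it comes to rest.) On that path it meets no new part of
the field, and our estimates do not apply.

\medskip
Below, $C$ and $\kappa$ denote positive constants. They may depend on the law
of $F$ and on auxiliary parameters, but not on $v_0$. A bound $O(\rho^{-N})$ is
meant to hold for every $N$.

\section{Auxiliary Processes}
\subsection{Time Discretization}

Put $\tau_0=0$ and
\[
X_n=X(\tau_n),\quad V_n=V(\tau_n),\quad \rho_n=|V_n|,\quad
\Delta_n=\max(\rho_n,1)^2,\quad\tau_{n+1}=\tau_n+\Delta_n .
\]
Let $\xi_n=V_{n+1}-V_n$. Let $\cG_n$ be the $\sigma$-algebra generated by the
trajectory up to time $\tau_n$, and let $\EE_n$, $\PP_n$ denote conditioning on
$\cG_n$. We want the steps to satisfy
\begin{equation}\label{C1}
|\xi_n|\le\rho_n^{3/5},\qquad |X_{n+1}-X_n-\Delta_nV_n|\le\Delta_n\rho_n^{3/5},
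\end{equation}
\begin{equation}\label{C2}
|\EE_n\xi_n-\Delta_nb(V_n)|\le\rho_n^{-1/3},\qquad
|\EE_n(\xi_n\otimes\xi_n)-\Delta_na(V_n)|\le\rho_n^{2/3}.
\end{equation}

Fix $M\ge5$. Step $n$ is \emph{free} if $\tau_n+|X_n|\le\rho_n^M$ and
$X[0,\tau_n]$ does not meet the half-ball
\begin{equation}\label{half}
\{x:\ |x-X_n|<3\rho_n^3,\ (x-X_n)\cdot V_n>0\}.
\end{equation}
This is a $\cG_n$-measurable condition. Let $I_n$ be the indicator of the event
that $|V(t)-V_n|\le\rho_n^{3/5}$ throughout $[\tau_n,\tau_{n+1}]$. Step $n$ is
\emph{typical} if $I_n=1$ and (\ref{C2}) holds with $I_n\xi_n$ in place of
$\xi_n$. A typical step satisfies (\ref{C1}).

The mixing of the field enters through the following lemma, which is proved in
the Appendix. It does not use (F3).

\begin{lemma}\label{step}
Uniformly in $v_0$, the probability that some step with $\rho_n\ge\rho$ is free
but not typical is $O(\rho^{-N})$.
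\end{lemma}

A free step has $n\le\tau_n\le\rho_n^M$. Hence, almost surely, only finitely
many steps are free but not typical.

\subsection{The Auxiliary Chain}

Let $K$ be a constant, as large as the estimates below require. An
\emph{approximating chain} is an adapted sequence $(\tau_n,X_n,V_n)$ with
$\tau_{n+1}=\tau_n+\rho_n^2$ that is killed at the first $n$ with $\rho_n<K$,
and satisfies (\ref{C1}) and (\ref{C2}) at all earlier $n$. It need not be
Markov.

We attach such a chain to the particle, starting from a given step $k$. Let
$\zeta$ be the first $n\ge k$ such that $\rho_n<K$, or step $n$ is not free, or
step $n$ is not typical. For $n<\zeta$ the chain makes the same step as the
particle. If the only condition that fails at $n=\zeta$ is $I_n=1$, we give the
chain the increment $\xi_n=0$. In all other cases with $n\ge\zeta$ we put
\[
\xi_n=\Delta_nb(V_n)+(\Delta_na(V_n))^{1/2}\omega_n,
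\]
where the $\omega_n$ are independent of each other and of $F$, and uniform on
$\{-1,1\}^d$. For $n\ge\zeta$ we put $X_{n+1}=X_n+\Delta_nV_n$.

Add $\omega_i$, $i<n$, to $\cG_n$. On a $\cG_n$-measurable event the increment
of the chain equals $I_n\xi_n$ of the particle and satisfies (\ref{C2}). On the
complement it is the artificial one. So this \emph{auxiliary chain} is an
approximating chain, and it agrees with the particle for $k\le n\le\zeta$. From
now on $\tau_n,X_n,V_n,\rho_n$ refer to the chain, while $X(t),V(t)$ refer to
the particle.

\section{Preliminaries}
\subsection{The Limiting Process}

\begin{lemma}\label{homog}
Assume {\rm(F3)}. For each $p\ne0$ there is a positive function
$\varphi_p\in C^3(\R^d\setminus0)$, homogeneous of degree $p$, with
$L\varphi_p=\mu(p)|v|^{-3}\varphi_p$. The constant $\mu(p)$ has the sign of
$(p+d-3)/p$. If $d=3$, there is $g\in C^3(S^2)$ such that
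$\psi(v)=\ln|v|+g(v/|v|)$ satisfies $L\psi=0$.
\end{lemma}
\proof
The formula $L(|v|^pg(v/|v|))=|v|^{p-3}(L_pg)(v/|v|)$ defines an elliptic
operator $L_p$ on the sphere with $C^3$ coefficients. Its principal eigenvalue
and positive eigenfunction give $\mu(p)$ and $\varphi=\varphi_p$. Put
$s=(3-d)/p$. The vector field $\varphi^{s-1}A\nabla\varphi$ is homogeneous of
degree $1-d$, so its flux through a centered sphere does not depend on the
radius. Integrating its divergence over an annulus gives
\[
\mu(p)\int|v|^{-3}\varphi^s
=\frac{1-s}2\int\varphi^{s-2}\,\nabla\varphi\cdot a\nabla\varphi .
\]
Both integrals are positive, which determines the sign.

For $d=3$ the same flux argument shows that $L\ln|v|$ and all functions $L_0g$
have mean zero on the unit sphere. The kernel of $L_0$ consists of constants. By
the Fredholm alternative its range consists of all H\"older functions of mean
zero, so we can solve $L_0g=-L\ln|v|$.
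\qed

\begin{lemma}\label{entrance}
Let $d\ge4$. The diffusion with generator $L$, started at $u\ne0$, neither hits
the origin nor explodes. As $u\to0$ it converges in law to a continuous process
$\overline V$ with $\overline V(0)=0$.
\end{lemma}
\proof
For $0<q<d-3$ we have $L\varphi_{-q}<0$, so the origin is not hit. Since
$\kappa\le L\varphi_3\le C$, there is no explosion, and the time $T_y$ needed to
reach the sphere of radius $y$ from inside has mean at most $Cy^3$.

The probability of first hitting the sphere of radius $2y$ in a given set is a
non-negative solution of $Lf=0$ in the punctured ball. By Harnack's inequality,
the hitting distributions from any two points of the sphere of radius $y$ are at
total variation distance at most $1-\kappa$. By scaling, $\kappa$ does not depend
on $y$. Iterating over dyadic spheres, we see that the law of the position at
time $T_y$ converges in total variation, as $u\to0$, to a law $\pi_y$. These
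laws are consistent with the diffusion. Hence we can concatenate diffusion paths
running from the sphere of radius $2^{i}$ to that of radius $2^{i+1}$,
$i\in\mathbb Z$, with entry laws $\pi_{2^i}$. The paths with $i<0$ have finite
total expected duration. This defines $\overline V$.

For a fixed $y$, the diffusion started at $u$ can be coupled with $\overline V$
so that, with probability tending to one as $u\to0$, they agree after their
respective times $T_y$. Before those times both stay in the ball of radius $y$,
and the times have mean $O(y^3)$. Let $u\to0$ and then $y\to0$.
\qed

\subsection{Estimates for an Approximating Chain}

Under (F3), Taylor's formula with (\ref{C1}) and (\ref{C2}) gives, for
$\varphi=\varphi_p$ and also for $\varphi=\psi$ with $p=0$,
\begin{equation}\label{taylor}
\EE_n\varphi(V_{n+1})-\varphi(V_n)=\Delta_nL\varphi(V_n)+O(\rho_n^{p-4/3}).
\end{equation}
For $\varphi=\varphi_p$ the main term is of order $\mu(p)\rho_n^{p-1}$. In
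particular $\varphi_3(V_n)-\kappa\tau_n$ is a submartingale. Therefore
\begin{equation}\label{exit}
\EE\big(\text{time until the chain is killed or has speed}\ge y\big)\le Cy^3 .
\end{equation}

The next lemma does not use (F3). In it, and in the next section, $k$ may be any
stopping time of the chain.

\begin{lemma}\label{freedman}
Let $\rho=\rho_k\ge2K$, $u\ge\rho^2$ and $C_0u\rho^{-2}\le y\le\rho/4$, where
$C_0$ is a large constant. Then
\begin{multline*}
\PP_k\big(|V_n-V_k|\ge y\text{ for some }n>k\text{ with }\tau_{n-1}\le\tau_k+u\big)\\
\le C\exp\big(-\kappa\min(y^2\rho/u,\ y\rho^{-3/5})\big).
\end{multline*}
\end{lemma}
\proof
Stop when $|V_n-V_k|\ge y$ or $\tau_n>\tau_k+u$. Until then the conditional
means of the increments add up to at most $Cu\rho^{-2}\le y/2$. Their
conditional variances add up to at most $Cu/\rho$, and each increment is at most
$C\rho^{3/5}$. Freedman's inequality \cite{Fr} says that a martingale with
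increments at most $J$ and total conditional variance at most $W$ rises by $z$
with probability at most $\exp(-z^2/(2W+2Jz))$. Apply it to each coordinate.
\qed

\section{Long Time Behavior}
\subsection{Growth of the Speed}

For dyadic $\rho$, let $\mathcal N(\rho)$ be the number of steps of the chain
with $\rho\le\rho_n<2\rho$.

\begin{lemma}\label{speed}
Let $d\ge4$ and $0<q<d-3$. For an approximating chain,
\begin{equation}\label{down}
\PP_k(\rho_n\le y\text{ for some }n\ge k)\le C(y/\rho_k)^q,\qquad
\EE_k\sum_{n\ge k}\rho_n^{-q-1}\le C\rho_k^{-q},
\end{equation}
where the sum is over the steps made before killing, and
\begin{equation}\label{occ}
\PP(\mathcal N(\rho)>x\rho)\le Ce^{-\kappa x}.
\end{equation}
If the chain is never killed, then almost surely $\ln\rho_n/\ln\tau_n\to1/3$.
\end{lemma}
\proof
By (\ref{taylor}) and Lemma~\ref{homog}, the process
$\varphi_{-q}(V_n)+\kappa\sum_{i<n}\rho_i^{-q-1}$ is a positive supermartingale.
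This gives (\ref{down}). Consequently, from any visit to $[\rho,2\rho)$ the
expected number of further visits is at most $C\rho$. With conditional
probability at least $1/2$ there are then at most $2C\rho$ of them, and
iteration gives (\ref{occ}).

If the chain is never killed, then $\rho_n\to\infty$ by (\ref{occ}). Fix
$\eps>0$. By (\ref{occ}), (\ref{down}), Lemma~\ref{freedman} and the
Borel--Cantelli lemma, the following hold for all large dyadic $\rho$. First,
$\mathcal N(\rho)\le\rho^{1+\eps}$. Second, once the speed has reached $\rho$ it
stays above $\rho^{1-\eps}$. Third, after first reaching $\rho$ it stays below
$4\rho$ for a time $\rho^{3-\eps}$. With $c_n=\max_{i\le n}\rho_i$, we get
$\kappa c_n^{3-\eps}\le\tau_n\le Cc_n^{3+\eps}$ and
$\rho_n\ge\kappa c_n^{1-\eps}$ for large $n$.
\qed

\subsection{Probability of a Near Self-Intersection}

In this subsection $d\ge3$, and the auxiliary chain starts at step $0$. Fix
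$0<\beta\le1/10$. We group the steps into \emph{windows} $[n_j,n_{j+1})$. Here
$n_0=0$, $r_j=\rho_{n_j}$, and $n_{j+1}$ is the first $n$ with
$\tau_n\ge\tau_{n_j}+r_j^{3-\beta}$. Window $j$ is \emph{straight} if
\[
|V_n-V_{n_j}|<r_j^{1-\beta/3}\quad\text{for all }n>n_j\text{ with }
\tau_{n-1}\le\tau_{n_j}+3r_j^{3-\beta}.
\]
For a straight window this range of $n$ includes $n_{j+2}$. By
Lemma~\ref{freedman}, for $r_j\ge2K$,
\begin{equation}\label{straight}
\PP_{n_j}(\text{window $j$ is not straight})\le C\exp(-\kappa r_j^{\beta/3}).
\end{equation}

The following local estimate takes the place of rotation invariance. At time
$t$ the position is spread over a region of size $r^{4-3\beta/2}$, and the lemma
bounds its density at the resolution $r^3$.

\begin{lemma}\label{local}
Let $k=n_j$ and $r=r_j\ge2K$. Let $x\in\R^d$ and
$t\in[\tau_k+r^{3-\beta},\tau_k+3r^{3-\beta}]$ be $\cG_k$-measurable, and let
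$n(t)$ be the first $n$ with $\tau_n\ge t$. Then
\[
\PP_k\big(\text{window $j$ is straight and }|X_{n(t)}-x|\le11r^3\big)
\le Cr^{-d+2d\beta}.
\]
\end{lemma}
\proof
The matrix $a_0=r\,a(V_k)$ is bounded and uniformly positive definite. Let
$\gamma(s,\cdot)$ be the centered Gaussian density with covariance $sa_0$, so
that $\partial_s\gamma=\frac12\mathrm{tr}(a_0\nabla^2\gamma)$. Put
\[
u_n=t-\tau_n,\qquad Z_n=X_n+u_nV_n-x,\qquad s_n=r^6+\frac{u_n^3}{3r},\qquad
W_n=\gamma(s_n,Z_n).
\]
Stop at $n(t)$, or earlier if $|V_n-V_k|\ge r^{1-\beta/3}$. We show that $W_n$
is almost a supermartingale.

Consider a step before stopping. Write $U=u_n+r^{7/3}$ and
$\eps_n=r^2/U\le r^{-1/3}$. Then $s_n$ is comparable to $U^3/r$, and
$r^{7/3}\le U\le4r^{3-\beta}$. The number $u_{n+1}=O(U)$ is $\cG_n$-measurable,
and (\ref{C1}) gives
\[
Z_{n+1}-Z_n=u_{n+1}\xi_n+O(r^{13/5}).
\]
Let $z=(Z_{n+1}-Z_n)/\sqrt{s_n}$ and $\lambda=(s_n-s_{n+1})/s_n$. From (\ref{C1})
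and (\ref{C2}),
\begin{align*}
|z|&\le Cr^{11/10}U^{-1/2}\le Cr^{-1/15},\\
|\EE_nz|&\le C\eps_n\big(U^{1/2}r^{-3/2}+r^{11/10}U^{-1/2}\big)
\le C\eps_nr^{-\beta/3},\\
\lambda&=\frac{u_{n+1}^2\Delta_n}{rs_n}+O(\eps_n^2)=O(\eps_n),\\
\EE_n(z\otimes z)&=\frac{u_{n+1}^2\Delta_n}{s_n}\,a(V_n)+O(\eps_nr^{-7/30})
=\lambda a_0+O(\eps_nr^{-\beta/3}).
\end{align*}
Expand $W_{n+1}=\gamma(s_n-\lambda s_n,Z_n+\sqrt{s_n}\,z)$ to second order in $z$
and first order in $\lambda$. The terms involving $\lambda a_0$ and $\lambda$
cancel by the heat equation. The remainder is controlled by
$\EE_n(|z|^3+\lambda|z|+\lambda^2)\le C\eps_nr^{-1/15}$.

If $|Z_n|\le\sqrt{s_n}\ln r$, the suitably scaled derivatives of $\gamma$ that
occur are at most $CW_n\ln^4r$, also at the intermediate points. Otherwise
$W_{n+1}\le Ce^{-\kappa\ln^2r}$. In both cases
\[
\EE_nW_{n+1}\le\big(1+C\eps_nr^{-\beta/3}\ln^4r\big)W_n+Ce^{-\kappa\ln^2r}.
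\]
There are at most $Cr$ steps before stopping, and $\sum\eps_n\le C\ln r$ along
every path. Hence the stopped value of $W$ has conditional mean at most
\[
CW_k+Cre^{-\kappa\ln^2r}\le Cr^{-d(4-3\beta/2)} .
\]
On the event in the lemma we stop at $n(t)$. There $|u_n|\le Cr^2$, so $s_n$ is
comparable to $r^6$ and $|Z_n|\le Cr^3$. Thus $W_n\ge\kappa r^{-3d}$, and
Markov's inequality completes the proof.
\qed

\medskip
We say that a \emph{return} occurs at $n\in[n_{j+1},n_{j+2})$ if $n\le\zeta$ and
\[
\dist(X_n,X[0,\tau_{n_j}])\le10r_j^3 .
\]
Let $H_j$ be the event that windows $0,\dots,j$ are straight and a return occurs
at some $n\in[n_{j+1},n_{j+2})$.

\begin{lemma}\label{return}
(a) If $r_j\ge2K$, then $\PP_{n_j}(H_j)\le C(j+1)\,r_j^{2-d+2d\beta}$.

(b) Let $n\le\zeta$. If all windows begun by step $n$ are straight and there is
no return at $n$, then $X[0,\tau_n]$ does not meet the half-ball (\ref{half}).

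(c) If $\zeta=\infty$, all windows are straight, there are no returns and
$\rho_n\to\infty$, then (\ref{A2}) holds.
\end{lemma}
\proof
(a) Put $r=r_j$. On $H_j$ the curve $X[0,\tau_{n_j}]$ consists of $j$ arcs (or
is a point, if $j=0$), and along each arc the velocity lies in a narrow cone.
This is a $\cG_{n_j}$-measurable property. Only the part of the curve within
distance $Cr^4$ of $X_{n_j}$ can cause a return. For each arc, that part lies in
a sub-arc of length at most $Cr^4$. It is therefore covered by $C(j+1)r$ balls of
radius $r^3$ with $\cG_{n_j}$-measurable centers.

Every $n\in[n_{j+1},n_{j+2})$ equals $n(t)$ for some $t$ in the grid of mesh
$r^2/2$ on the time interval of Lemma~\ref{local}. This grid has at most $Cr$
points. Apply Lemma~\ref{local} to each center and each grid point.

(b) Let $n\in[n_{j+1},n_{j+2})$. On $[\tau_{n_j},\tau_n]$ the velocity of the
particle is within $2r_j^{1-\beta/3}$ of $V_{n_j}$. So $V(s)\cdot V_n>0$ there,
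and $(X(s)-X_n)\cdot V_n\le0$. The earlier part of the trajectory is at distance
more than $10r_j^3>3\rho_n^3$. If $n<n_1$, there is no earlier part.

(c) Let $t\in[\tau_n,\tau_{n+1}]$ with $n\in[n_{j+1},n_{j+2})$. For large $t$ we
have $t^->\tau_{n_j}$, and $V(s)=V_{n_j}+o(r_j)$ on $[\tau_{n_j},t]$. Hence the
arc between times $\tau_{n_j}$ and $t^-$ is at distance at least
$|V(t)|^{7/2}/2$ from $X(t)$. The earlier part is at distance at least
$(9-o(1))r_j^3$.
\qed

\subsection{The Exceptional Event}

The case $y=0$ of the next lemma gives Theorem~\ref{t1}(a). The additional
factor for large $y$ will be used in Section~\ref{rec}.

\begin{lemma}\label{exc}
Let $d\ge4$ and $\eps>0$. For $|v_0|\ge1$ and $0\le y\le|v_0|$,
\[
\PP\Big(\Omega_{v_0}^c\cap\big\{\inf_{t\ge0}|V(t)|\ge y\big\}\Big)
\le C|v_0|^{3-d+\eps}(1+y)^{-1/2}.
\]
\end{lemma}
\proof
We may assume that $r=|v_0|$ is large. Choose $q<d-3$ close to $d-3$, then a
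small $\theta>0$, and then $\beta$ with $(2d+1)\beta+2\beta/\theta\le1/2$. Take
$M=5/\theta$. Let $c_n=\max_{i\le n}\rho_i$, and let $\nu$ be the first $n$ with
$\rho_n<c_n^\theta$. Before $\nu$ the speed is at least $r^\theta\ge2K$. We
exclude three events.

\smallskip
\emph{The event $S_1$.} It occurs if a window begun before $\nu$ is not
straight, or $\mathcal N(\rho)>\rho\max(\rho,r)^\beta$ for some dyadic $\rho$, or
the particle has a free step with speed at least $r^\theta$ that is not typical.
Sum (\ref{straight}) over the windows by means of (\ref{down}), and use
(\ref{occ}) and Lemma~\ref{step}. This gives $\PP(S_1)=O(r^{-N})$.

Outside $S_1$, for $n<\nu$ we have $\tau_n\le Cc_n^{3+\beta}$ and
$|X_n|\le Cc_n^{4+\beta}$. Hence
\begin{equation}\label{poly}
\tau_n+|X_n|\le c_n^5\le\rho_n^M .
\end{equation}
A straight window $i$ contains at least $\kappa r_i^{1-\beta}$ steps with speeds
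within a factor $2$ of $r_i$. Counting windows in each dyadic range of speeds,
we get outside $S_1$
\begin{equation}\label{count}
j+1\le Cc_{n_j}^{2\beta}\le C_1r_j^{2\beta/\theta}\qquad\text{whenever }n_j<\nu .
\end{equation}

\emph{The event $S_2$.} It occurs if $\nu<\infty$ and $\rho_\nu\ge y$. Then
$c_\nu\ge\max(r,y^{1/\theta})$. So for some dyadic
$c\ge\frac12\max(r,y^{1/\theta})$ the speed falls below $(2c)^\theta$ after
having reached $c$. By (\ref{down}),
\[
\PP(S_2)\le C\max(r,y^{1/\theta})^{-q(1-\theta)}\le Cr^{3-d+\eps}(1+y)^{-1/2}.
\]
The last step uses
$\max(r,y^{1/\theta})\ge r^{1-\sqrt\theta}\max(1,y)^{1/\sqrt\theta}$ and the
choice of $q$ and $\theta$.

\smallskip
\emph{The event $S_3$.} It occurs if $H_j$ holds for some $j$ with $n_j<\nu$,
$r_j\ge y$ and $j+1\le C_1r_j^{2\beta/\theta}$. By Lemma~\ref{return}(a) and the
choice of $\beta$,
\[
\PP(S_3)\le C(1+y)^{-1/2}\,\EE\sum_{j:\,n_j<\nu}r_j^{-q-\beta}.
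\]
With conditional probability at least $1/2$, window $j$ is straight. In that case
it contributes at least $\kappa r_j^{-q-\beta}$ to $\sum_n\rho_n^{-q-1}$. So the
expectation above is at most $Cr^{-q}$, by (\ref{down}).

\smallskip
Now suppose that $\inf|V|\ge y$ and that none of $S_1,S_2,S_3$ occurs. Assume
that there is a first index $n$ which equals $\nu$ or $\zeta$, or at which a
return occurs. Up to $n$ the chain agrees with the particle, so its speed is at
least $y$. As $S_2$ fails, $n<\nu$. As $S_3$ fails and (\ref{count}) holds, there
is no return at $n$. By (\ref{poly}) and Lemma~\ref{return}(b), step $n$ is free.
As $S_1$ fails, it is typical. Thus $n\ne\zeta$, a contradiction.

Therefore $\zeta=\nu=\infty$, all windows are straight, and there are no
returns. Lemma~\ref{speed} gives (\ref{A1}) almost surely, and
Lemma~\ref{return}(c) gives (\ref{A2}).
\qed

\section{The Convergence in Distribution}

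Here we prove Theorem~\ref{t1}(b). The second component is the integral of the
first, so it suffices to treat $V(c^3t)/c$.

Take $M=5$. On $\Omega_{v_0}$ the speed tends to infinity, and all sufficiently
late steps are free by (\ref{A1}) and (\ref{A2}). Almost surely all sufficiently
late steps are also typical, by Lemma~\ref{step}.

Let $\mathrm Q=\PP(\,\cdot\,|\,\Omega')$, and let $\mathrm Q_k$ be the measure
with density $\PP_k(\Omega')/\PP(\Omega')$ with respect to $\PP$. By martingale
convergence, the law of the trajectory under $\mathrm Q_k$ tends to its law
under $\mathrm Q$ in total variation. The density is $\cG_k$-measurable, so the
auxiliary chain started at step $k$ is still an approximating chain under
$\mathrm Q_k$. Moreover $\mathrm Q_k(\zeta=\infty)\to1$. On $\{\zeta=\infty\}$ the
chain is never killed, and during step $n$ the velocity of the particle is
within $\rho_n^{3/5}$ of $V_n$.

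Fix $k$ and $\eps>0$, and let $n_*$ be the first $n\ge k$ with
$\rho_n\ge\eps c$. The segment of the trajectory before $\tau_k$ is negligible as
$c\to\infty$. By (\ref{exit}), the probability that the chain is neither killed
nor reaches speed $\eps c$ within time $\eps^2c^3$ is at most $C\eps$. On
$\{n_*<\infty\}$ we have $\rho_{n_*}/c\to\eps$ in probability.

Condition on $\{n_*<\infty\}$, and consider the chain after $n_*$, with
velocities divided by $c$ and times divided by $c^3$. While it remains in a fixed
annulus about the origin, (\ref{C1}) and (\ref{C2}) have the following
consequences. The jumps and the time steps tend to zero uniformly. Per unit
time, the conditional means and covariances of the increments differ from $b$
and $a$ by $O(c^{-1/3})$. By the diffusion approximation theorem
\cite[Theorem 7.4.1]{EK}, applied up to the exit from the annulus, the stopped
processes are tight and every limit solves the stopped martingale problem for
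$L$. That problem is well posed, and by Lemma~\ref{entrance} the annulus may be
enlarged to $\R^d\setminus0$. So every subsequential limit is the diffusion with
generator $L$, started from some law on the sphere of radius $\eps$.

By Lemma~\ref{entrance}, all these diffusions are close in law to $\overline V$
when $\eps$ is small. The omitted initial segment has rescaled speed at most
$2\eps$. Its rescaled duration is at most $2\eps^2$, outside an event of
probability $C\eps+\mathrm Q_k(\zeta<\infty)+o(1)$. Let $c\to\infty$, then
$\eps\to0$, and then $k\to\infty$. This proves Theorem~\ref{t1}(b).

\section{Recurrence of the Velocity}\label{rec}

We now prove Theorem~\ref{t1}(c) and Theorem~\ref{t2}. We write $\PP^v$ for the
law of the motion with initial velocity $v$.

\subsection{Two Estimates}

\begin{lemma}\label{tail}
Let $d\ge2$. There is $D_0$ such that, for $c\ge1$ and $|v|\ge D_0c$,
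\[
\PP^v\Big(\min_{0\le t\le c^3}|V(t)|\le c\Big)
\le C\exp(-\kappa|v|^3/c^3)+O(|v|^{-N}).
\]
\end{lemma}
\proof
Apply Lemma~\ref{freedman} to the auxiliary chain with $k=0$, $u=c^3+|v|^2$ and
$y=|v|/4$. Outside an event of the stated probability, $|V_n-v|<|v|/4$ for all
$n$ with $\tau_{n-1}\le c^3$. Exclude also the event of Lemma~\ref{step}, with
$M=5$ and $\rho=|v|/2$. By induction, each step with $\tau_n\le c^3$ is then
free, because $V(s)\cdot V_n>0$ for all $s\le\tau_n$, and hence typical. So the
particle follows the chain, and its speed stays above $|v|/2>c$.
\qed

\begin{lemma}\label{three}
Let $d=3$. For every $D>1$,
\[
\lim_{c\to\infty}\ \sup_{c\le|v|\le Dc}\PP^v\Big(\inf_{t\ge0}|V(t)|\ge c\Big)=0 .
\]
\end{lemma}
\proof
Fix $D'>D$ and $T$, and take $M=5$, $\beta=1/10$. Let $\nu$ be the first $n$ such
that $\rho_n<c$, or $\rho_n>D'c$, or $\tau_n>Tc^3$. At most $Cc^\beta$ windows
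begin before $\nu$. By (\ref{straight}) and Lemma~\ref{return}(a), the
probability that one of them is not straight, or that a return occurs before
$\nu$, is $O(c^{2\beta}c^{-1+6\beta})=o(1)$. By Lemmas~\ref{return}(b)
and~\ref{step}, we have $\zeta\ge\nu$ with probability $1-o(1)$.

There are $O(c)$ steps before $\nu$, so (\ref{taylor}) gives
$\EE\psi(V_\nu)=\psi(v)+O(c^{-1/3})$. Since $\psi-\ln|\cdot|$ is bounded,
\[
\PP(\rho_\nu>D'c)\le\frac{\ln D+C'}{\ln D'}+o(1),
\]
where $C'$ depends only on the field. By (\ref{exit}),
$\PP(\tau_\nu>Tc^3)\le C'(D')^3/T$. In the remaining case $\rho_\nu<c$. Let
$c\to\infty$, then $T\to\infty$, and then $D'\to\infty$.
\qed

\subsection{The Flux of Escaping Orbits}

On the space of pairs $(F,v)$ consider the flow and the measure
\[
\Phi_t(F,v)=\big(F(X(t)+\cdot),V(t)\big),\qquad m=\PP\times\mathrm{Leb}.
\]
The flow preserves $m$. Indeed, for fixed $F$ the Newtonian flow
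$(x,v)\mapsto(X_t(x,v),V_t(x,v))$ preserves Lebesgue measure. If $\chi\ge0$,
$\int\chi=1$ and $g\ge0$, this fact and stationarity give
\begin{align*}
\int g\circ\Phi_t\,dm
&=\EE\iint\chi(x)\,g\big(F(X_t(x,v)+\cdot),V_t(x,v)\big)\,dx\,dv\\
&=\EE\iint\chi(X_{-t}(x,v))\,g(F(x+\cdot),v)\,dx\,dv\\
&=\EE\iint\chi(x+X_{-t}(0,v))\,g(F,v)\,dx\,dv=\int g\,dm .
\end{align*}

For $d\le3$, let $S$ be the set of pairs with $|V(t)|\to\infty$ as
$t\to+\infty$. For $d\ge4$, let $S$ be the set of those pairs for which, in
addition, (\ref{A1}) or (\ref{A2}) fails. In both cases $S$ is invariant.

\begin{lemma}\label{flux}
$m(S)=0$.
\end{lemma}
\proof
Let $S_r\subseteq S$ consist of the pairs for which the last time with
$|V(t)|\le r$ exists and lies in $[0,1)$. The sets $\Phi_nS_r$, $n\in\mathbb Z$,
are disjoint. As $r$ also runs over the positive integers, they cover $S$. So it
is enough to prove that $m(S_r)=0$. For $c>r$ let
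\[
E_c=\Big\{(F,v)\in S:\ \inf_{t\ge0}|V(t)|\ge c,\
\min_{-c^3\le t\le0}|V(t)|\le c\Big\}.
\]
An orbit starting in $S_r$ lies in $E_c$ during the $c^3$ units of time that
follow its last visit to $\{|V|\le c\}$. Hence
\begin{equation}\label{lower}
m(E_c)\ge\sum_nm(S_r\cap\Phi_{-n}E_c)\ge(c^3-1)\,m(S_r).
\end{equation}

We claim that $m(E_c)=o(c^3)$. The backward motion from $(F,v)$ is the forward
motion from $(F,-v)$ with the velocity reversed. So by Lemma~\ref{tail}, for
$D\ge D_0$,
\begin{equation}\label{far}
m(E_c\cap\{|v|\ge Dc\})\le Cc^de^{-\kappa D}+O((Dc)^{-N}).
\end{equation}
For $d=2$ take $D=D_0$. This gives $m(E_c)=O(c^2)$. For $d=3$,
Lemma~\ref{three} shows that the part of $E_c$ with $|v|\le Dc$ has measure
$o(c^3)$ for each fixed $D$. We then let $D\to\infty$ in (\ref{far}). For
$d\ge4$ take $D=c^\eps$, so that (\ref{far}) tends to zero. By Lemma~\ref{exc}
with $y=c$, the rest of $E_c$ has measure at most
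\[
Cc^{-1/2}\int_{c\le|v|\le c^{1+\eps}}|v|^{3-d+\eps}\,dv
\le Cc^{(3+\eps)(1+\eps)-1/2},
\]
which is $o(c^3)$ for small $\eps$. The claim and (\ref{lower}) give $m(S_r)=0$.
\qed

\medskip
It remains to show that $m$-almost every pair with non-recurrent velocity has
$|V(t)|\to\infty$. This is the usual argument behind the Hopf decomposition.
Such a pair belongs to one of the countably many sets
\[
W=\{(F,v):\ v\in B,\ V(t)\notin B\text{ for all }t\ge T\},
\]
where $B$ is a ball with rational center and radius, and $T$ is a positive
integer. The times that an orbit spends in $W$ form a set of diameter at most
$T$. Thus, for $g\ge0$,
\[
\int_W\int_0^\infty g\circ\Phi_t\,dt\,dm
=\int g\int_0^\infty1_W\circ\Phi_{-t}\,dt\,dm\le T\int g\,dm .
\]
Take $g=(1+|F(0)|)1_{\{|v|\le y\}}$, which is integrable. We find that almost
every orbit starting in $W$ spends a finite time in $\{|V|\le y\}$, and that its
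velocity has finite total variation during that time. So eventually
$|V(t)|>y-1$. As $y$ is arbitrary, $|V(t)|\to\infty$.

Together with Lemma~\ref{flux} and Fubini's theorem, this proves
Theorem~\ref{t1}(c) and Theorem~\ref{t2}.

\section{Appendix}

We prove Lemma~\ref{step}. Here $\tau_n,X_n,V_n$ refer to the particle. Fix $n$
and a large $\rho$, and let $E$ be the event that step $n$ is free and
$\rho\le\rho_n<2\rho$. It suffices to show that the step is typical on $E$,
outside an event of probability $O(\rho^{-N})$, uniformly in $n$. We can then sum
over $n\le(2\rho)^M$ and over dyadic $\rho$.

Put $\delta=1/100$ and $h=\rho^{-1+\delta}$. We write $O_*(y)$ for a random
variable whose $L^p$ norm is at most $C_py$ for every $p<\infty$.

\medskip\noindent{\bf A bound on the field.}
For every $\eps\in(0,1/2)$, condition (F1) implies that
\[
\Lambda_0=1+\sup_x\frac{|F(x)|+|\nabla F(x)|+|\nabla^2F(x)|}{(1+|x|)^\eps}
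\]
has all moments. On $E$, equation (\ref{newton}) shows that the particle stays
in the ball of radius $(C\rho^{M+4}\Lambda_0)^2$ during
$[\tau_n,\tau_{n+1}+h]$. Taking $\eps$ small, we obtain a random variable
$\Lambda=O_*(\rho^\delta)$, $\Lambda\ge1$, that bounds $F$, $\nabla F$ and
$\nabla^2F$ at all points used below.

\medskip\noindent{\bf Two conditional expectations.}
Let $T$ be the first time after $\tau_n$ with $|V-V_n|=\rho/100$, or
$\tau_{n+1}$ if that comes earlier. For $s\ge0$ put $t=\tau_n+s$, $x=X(t)$ and
$v=V(t)$. Let $\mathcal F_t$ be generated by the trajectory up to time $t$, and
let $\chi_s$ be the indicator of $E\cap\{t<T\}$. We claim that, uniformly in $s$,
\begin{align}
\chi_s\big(\EE[F(X(t+h))\,|\,\mathcal F_t]-b(v)\big)&=O_*(\rho^{-3}),\label{m1}\\
\chi_s\big(\EE[(V(t+h)-v)\otimes F(X(t+h))\,|\,\mathcal F_t]-A(v)\big)
&=O_*(\rho^{-2}).\label{m2}
\end{align}
For $u\le h$ we have $|X(t+u)-x-uv|\le\Lambda h^2$. Taylor's formula therefore
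gives
\begin{multline}\label{e1}
F_j(X(t+h))=F_j(x+hv)\\
+\sum_i\int_0^h(h-u)F_i(x+uv)\,\partial_iF_j(x+hv)\,du+O(\Lambda^3h^4),
\end{multline}
\begin{equation}\label{e2}
(V(t+h)-v)_i\,F_j(X(t+h))=\int_0^hF_i(x+uv)F_j(x+hv)\,du+O(\Lambda^3h^3).
\end{equation}
The remainders are within the bounds in (\ref{m1}) and (\ref{m2}). For
non-random $(x,v)$, the main terms have expectations
\[
\sum_i\int_0^hu\,\partial_iR_{ij}(uv)\,du\qquad\text{and}\qquad
\int_0^hR_{ij}(uv)\,du .
\]
These equal $b_j(v)$ and $A_{ij}(v)$ up to $O(\rho^{-N})$, because
$h|v|\ge\kappa\rho^\delta$. It remains to see that conditioning on $\mathcal F_t$
has a negligible effect.

When $\chi_s=1$, the curve $X[0,t]$ avoids the closed ball of radius
$\frac34h|v|$ about $x+hv$. Indeed, this ball lies in the half-ball
(\ref{half}), so it is avoided before time $\tau_n$. It also lies in the
half-space $\{x':(x'-x)\cdot V_n>0\}$, and $X\cdot V_n$ increases on
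$[\tau_n,t]$.

Fix $u\in[0,h]$. Let $\eta(x,v)$ be either $G(x+hv)$ or $F_i(x+uv)G(x+hv)$,
where $G$ is a component of $F$ or of $\nabla F$. Let $\bar\eta(v)$ be its
expectation for non-random $(x,v)$. We estimate
$\EE[H(\eta(x,v)-\bar\eta(v))]$ for an arbitrary $\mathcal F_t$-measurable $H$
with $|H|\le\chi_s$.

Divide the range of $(x,v)$ into cubes of side $\rho^{-N'}$. There are
polynomially many cubes in $\rho$. Replacing $(x,v)$ by the center $(x',v')$ of
its cube costs $O(\rho^{-N'+2\delta})$ in total. Let $H'$ be $H$ times the
indicator that $(x,v)$ lies in a given cube. Two fields that agree outside a ball
have the same trajectory until it enters that ball. Hence $H'$ is determined by
the field outside the ball of radius $\frac23h|v'|$ about $x'+hv'$. There are two
cases.
\begin{itemize}
\item Suppose that $u\ge3h/4$, or that the factor $F_i$ is absent. Then
$\eta(x',v')$ is determined by the field in the concentric ball of radius
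$\frac13h|v'|$. We apply (\ref{cov}) to $\eta(x',v')$ and $H'$.
\item Otherwise, both $H'F_i(x'+uv')$ and $F_i(x'+uv')$ are determined by the
field outside the concentric ball of radius $\frac15h|v'|$. We apply (\ref{cov})
to each of them and the centered variable $G(x'+hv')$. This bounds
$\EE[H'\eta(x',v')]$ and $\bar\eta(v')$ separately.
\end{itemize}
In either case the cube contributes $O(\rho^{-N})$, by (F2). Since $N'$ is
arbitrary, $\chi_s(\EE[\eta\,|\,\mathcal F_t]-\bar\eta(v))$ is $O(\rho^{-N})$ in
$L^1$. It is $O_*(\rho^{2\delta})$ as well, so by interpolation it is
$O_*(\rho^{-N})$. Integrating over $u$ in (\ref{e1}) and (\ref{e2}) proves
(\ref{m1}) and (\ref{m2}).

\medskip\noindent{\bf The size of the increment.}
Let $w(t)=V(t)-V_n$. On $E$, for $\tau_n\le t\le T$,
\begin{equation}\label{shift}
w(t)=\int_{\tau_n}^tF(X(t'+h))\,dt'+O(h\Lambda).
\end{equation}
By (\ref{m1}),
\[
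\chi_sF(X(\tau_n+s+h))=\chi_sb(V(\tau_n+s))+O_*(\rho^{-3})+D_s .
\]
Here $D_s=O_*(\rho^\delta)$ is $\mathcal F_{\tau_n+s+h}$-measurable and has mean
zero given $\mathcal F_{\tau_n+s}$. For each $s\in[0,h)$, the variables
$D_{s+ih}$, $0\le i\le4\rho^2/h$, are thus martingale differences. By the
Burkholder and Doob inequalities, their maximal partial sum is
$O_*(\rho^{1+\delta}h^{-1/2})$. Integrate over $s\in[0,h)$, and note that $b$
contributes $O(1)$ to (\ref{shift}). We obtain
\begin{equation}\label{size}
1_E\sup_{\tau_n\le t\le T}|w(t)|=O_*(\rho^{1/2+2\delta}).
\end{equation}
So on $E$, outside an event of probability $O(\rho^{-N})$, we have $I_n=1$,
$T=\tau_{n+1}$ and $I_n\xi_n=w(T)$.

\medskip\noindent{\bf The moments of the increment.}
Before time $T$ we have $|b(V(t))-b(V_n)|\le C\rho^{-3}|w(t)|$. Hence
(\ref{shift}), (\ref{m1}) and (\ref{size}) give
\[
1_E\big(\EE_n(I_n\xi_n)-\Delta_nb(V_n)\big)=O_*(\rho^{-1/2+2\delta}).
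\]
Next,
\[
w(T)\otimes w(T)=\int_{\tau_n}^T\big(w(t)\otimes F(X(t))+F(X(t))\otimes w(t)\big)\,dt .
\]
Replacing $t$ by $t+h$ in the integrand changes the integral by $O_*(1)$ on $E$.
Write $w(t+h)=w(t)+(V(t+h)-V(t))$ and use (\ref{m1}), (\ref{m2}) and
(\ref{size}). On $E\cap\{t<T\}$ this yields
\[
\EE[w(t+h)\otimes F(X(t+h))\,|\,\mathcal F_t]=A(V_n)+O_*(\rho^{-3/2+2\delta}).
\]
Integration gives
\[
1_E\big(\EE_n(I_n\xi_n\otimes\xi_n)-\Delta_na(V_n)\big)=O_*(\rho^{1/2+2\delta}).
\]
Since $-1/2+2\delta<-1/3$ and $1/2+2\delta<2/3$, Chebyshev's inequality shows
that (\ref{C2}) holds for $I_n\xi_n$ on $E$, outside an event of probability
$O(\rho^{-N})$. This proves Lemma~\ref{step}.
\qed

\end{document}
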